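# Conjugacy of minimal subshifts: universality and growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conjugacy of minimal $\mathbb Z$-subshifts is not a universal countable Borel equivalence relation. The same holds over every group of subexponential growth. In contrast, conjugacy of free minimal binary subshifts is universal over every non-amenable group and every solvable group of exponential growth. It is non-treeable over every finitely generated group that is not virtually cyclic. In particular, conjugacy of Toeplitz $\mathbb Z^2$-subshifts is neither hyperfinite nor universal. A related counting argument shows that every $\mathbb Z$-subshift has a characteristic measure.

## 1. Introduction

Throughout, $G$ is a countably infinite group. A *subshift* is a nonempty closed shift-invariant subset of $A^G$, with $A$ finite. Write $\cong_G$ for topological conjugacy on the free minimal subshifts of $\{0,1\}^G$. This is a countable Borel equivalence relation.

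Such a relation is *universal* if every countable Borel equivalence relation Borel reduces to it. It is *treeable* if its classes are the components of an acyclic Borel graph. Hyperfinite relations, such as eventual equality $E_0$ on $2^{\mathbb N}$, are treeable.

### Previous results

Clemens [Cl] proved that conjugacy of arbitrary $\mathbb Z$-subshifts is universal, and asked about minimal ones. Gao, Jackson and Seward asked for the complexity of $\cong_G$ for general $G$ [GJS, Problem 9.4.11]. Whether the relation for $\mathbb Z$ is hyperfinite or universal is Question 1.8 of the problem list [B+]. The best previous results are the following.

* $E_0$ reduces to $\cong_G$ for every $G$, and $\cong_G$ is hyperfinite if $G$ is locally finite [GJS]. Thomas [Th] proved the lower bound for Toeplitz $\mathbb Z$-subshifts.
* If $G$ is residually finite and non-amenable, then $\cong_G$ is not hyperfinite (Sabok and Tsankov [ST]).
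* Conjugacy is hyperfinite on several special classes of Toeplitz $\mathbb Z$-subshifts [Ka, DP, GLPS].

Sabok and Tsankov point out that non-universality was unknown even for Toeplitz $\mathbb Z$-subshifts. They also ask whether Toeplitz conjugacy is hyperfinite over every residually finite amenable group [ST, Question 1.3]. The recent solution of the conjugacy problem for Cantor minimal systems [D+] uses inverse limits and does not decide the symbolic case. To my knowledge, universality of $\cong_G$ had not been decided for any group that is not locally finite.

### New results

**Theorem A.** *Suppose every finitely generated subgroup of $G$ has subexponential growth, for example $G=\mathbb Z^d$ with $d\ge1$. Then conjugacy of minimal $G$-subshifts, over arbitrary finite alphabets, is not universal. In fact it admits no countable-to-one Borel homomorphism from the orbit relation of the shift action of the free group $F_3$ on $[0,1]^{F_3}$.*

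**Theorem B.** *Suppose $G$ is non-amenable, or some finitely generated subgroup of $G$ has a virtually solvable quotient of exponential growth. Then $\cong_G$ is universal.*

**Theorem C.** *If some finitely generated subgroup of $G$ is not virtually cyclic, then $\cong_G$ is not treeable. For $G=\mathbb Z^d$ with $d\ge2$, its restriction to Toeplitz subshifts is not treeable.*

Theorem A settles the universality question for $\mathbb Z$. Theorem B solves the Gao–Jackson–Seward problem for the groups it covers. Theorem C answers the question of Sabok and Tsankov about amenable groups negatively. Theorems A and B and the Tits alternative give a dichotomy.

**Corollary D.** *If $G$ is linear or virtually solvable, then $\cong_G$ is universal if and only if some finitely generated subgroup of $G$ has exponential growth.*

I do not decide whether $\cong_{\mathbb Z}$ is hyperfinite, or whether Corollary D holds for all amenable groups.

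Frisch and Tamuz [FT, Question 1.3] asked whether every $\mathbb Z$-subshift has a *characteristic measure*, meaning a probability measure invariant under all automorphisms. This was known for zero entropy [FT], for language stable shifts [CK], and for a further class in [CCKP]. An entropy version of the count behind Theorem A answers the question.

**Theorem E.** *Every $\mathbb Z$-subshift has a characteristic measure of maximal entropy.*

### Method

Theorems B and C take the viewpoint of commuting actions from Frisch, Seward and Zucker [FSZ]. They give a minimal $G$-flow many automorphisms by building a $(G\times F_2)$-flow. Patterns are planted along spaced sets so that every $G$-orbit sees them, and Baire category gives $G$-minimality.

Our constructions use a second group that *permutes* a family of $G$-minimal sets, so that it acts by conjugacies. The new constraint is that these sets must be subshifts for $G$ alone. The planted data must therefore be passed between nearby sites, which we arrange with structures called wirings. For non-amenable groups, these come from paradoxical decompositions like those used in [FSZ]. Theorem A shows that a group of subexponential growth has too little room for any such scheme to be universal.

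### Conventions

The shift action is $(gz)(h)=z(hg)$. Let $V\subset G$ be finite. A set $S$ is *$V$-spaced* if $h\notin Vg$ for distinct $g,h\in S$. It is *$V$-syndetic* if it meets every $Vg$, and *syndetic* if this holds for some $V$. If $V$ is symmetric and contains $e$, every maximal $V$-spaced set is $V$-syndetic.

A point $z\in A^G$ has minimal orbit closure if and only if $\{g:(gz)|_T=z|_T\}$ is syndetic for every finite $T$.

A *block map with window $W$* computes $\varphi(z)(g)$ from $(z(wg))_{w\in W}$ by a fixed rule, with $W$ finite. Every conjugacy is the restriction of a block map, and there are countably many block maps. Spaces of subshifts carry the Vietoris topology. The map taking a point to its orbit closure is Borel.

## 2. Proof of Theorem A

Let $\Sigma$ consist of the free generators of $F_3$ and their inverses. Give $\Omega=[0,1]^{F_3}$ the product Lebesgue measure $\mu$. Note that $(\gamma\omega)(e)=\omega(\gamma)$.

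Suppose $f$ is a countable-to-one Borel map from $\Omega$ to minimal subshifts, with $f(s\omega)$ conjugate to $f(\omega)$ for all $s\in\Sigma$ and $\omega\in\Omega$. A Borel reduction would be such a map.

**Step 1: finitely many rules.** By the Lusin–Novikov theorem, $\Omega$ has a countable Borel partition with $f$ injective on each piece. Refine it so that on each piece the alphabet is fixed and, for each $s\in\Sigma$, a single block map takes $f(\omega)$ onto $f(s\omega)$.

Lusin's theorem now gives disjoint compact sets $K_1,\dots,K_N$, a finite alphabet $A$, and block maps $\varphi_{i,s}$ of $A^G$ such that:

* $K=\bigcup_iK_i$ has measure greater than $9/10$;
* $f$ is continuous and injective on each $K_i$;
* $\varphi_{i,s}(f(\omega))=f(s\omega)$ for $\omega\in K_i$ and $s\in\Sigma$.

Let $W\ni e$ be a common window for these maps. By the growth hypothesis, $|W^k|=o(2^k)$.

**Step 2: one pattern nearly determines $\omega(e)$.** Put $\delta=1/(12N)$. We claim there is a finite $F\subset G$ with this property: if $\omega,\omega'$ lie in the same $K_i$, and some $z\in f(\omega)$ and $z'\in f(\omega')$ agree on $F$, then $|\omega(e)-\omega'(e)|<\delta$.

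Otherwise, let $F$ exhaust $G$ and pass to limits using compactness and continuity. We obtain $\omega\ne\omega'$ in one $K_i$ with $f(\omega)\cap f(\omega')\neq\emptyset$. Minimal subshifts that intersect are equal, so this contradicts injectivity.

Hence for each $i$ and $p\in A^F$ there is an interval $J(i,p)$ of length $\delta$ such that
$$\omega\in K_i,\quad z\in f(\omega)\quad\Longrightarrow\quad \omega(e)\in J(i,z|_F).\tag{1}$$

**Step 3: trees inside $K$.** We use a pruning argument familiar from invariant percolation (compare [Hä]). Put $K^0=K$, and let $K^{t+1}$ consist of those $\omega\in K^t$ with $s\omega\in K^t$ for at least three $s\in\Sigma$. Define
$$\mathcal E(L)=\sum_{s\in\Sigma}\mu(L\cap s^{-1}L).$$
Then $\mathcal E(K)\ge6\cdot\frac8{10}$. For $R=K^t\setminus K^{t+1}$, invariance of $\mu$ gives
$$\mathcal E(K^t)-\mathcal E(K^{t+1})\le2\sum_s\mu(R\cap s^{-1}K^t)\le4\mu(R).$$
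So $K^\infty=\bigcap_tK^t$ satisfies $\mathcal E(K^\infty)\ge 4/5$, and therefore $\mu(K^\infty)>0$. Each $\omega\in K^\infty$ has $s\omega\in K^\infty$ for at least three $s$.

**Step 4: counting.** Fix $k$, put $m=2^{k+1}-1$, and let $\omega\in K^\infty$. The Cayley tree of $F_3$, with edges $\{\gamma,s\gamma\}$, contains a full binary subtree $T$ of depth $k$, rooted at $e$, with $\gamma\omega\in K$ for all $\gamma\in T$. It has $m$ vertices. Define $i(\gamma)$ by $\gamma\omega\in K_{i(\gamma)}$.

Choose $z_e\in f(\omega)$. When $s\gamma$ is a child of $\gamma$ in $T$, put $z_{s\gamma}=\varphi_{i(\gamma),s}(z_\gamma)$. Then $z_\gamma\in f(\gamma\omega)$, so (1) gives
$$\omega(\gamma)\in J(i(\gamma),z_\gamma|_F)\qquad(\gamma\in T).$$
These $m$ intervals are determined by $T$, the function $i$, and the pattern $z_e|_{W^kF}$. There are at most $6^m$ trees and $N^m$ functions. Each choice confines $\omega$ to a set of measure at most $\delta^m$. Consequently
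$$\mu(K^\infty)\le |A|^{|W^k||F|}(6N\delta)^m=|A|^{o(2^k)}\,2^{-m}\longrightarrow0.$$
This contradicts Step 3. ∎

**Remark.** For $G=\mathbb Z$, take $F$ and $W$ to be symmetric intervals and allow each $\varphi_{i,s}$ to include a reflection. The same proof shows that flip conjugacy of minimal subshifts is not universal. So the reduction through topological full groups discussed in [ST] cannot by itself prove Thomas's conjecture that isomorphism of finitely generated simple amenable groups is universal.

## 3. From wirings to minimal subshifts

Let $I$ be a nonempty countable set of *labels*, and let $\Pi$ be a finite set of maps $I\to I$. A **wiring** consists of a set $S\subset G$, a finite set $D\subset G$, a labelling $\ell:S\to I\cup\{\infty\}$, and *pointers* $p_\pi:S\to D$ for $\pi\in\Pi$, such that:

* **(W1)** $\ell^{-1}(i)$ is syndetic for every $i\in I$;
* **(W2)** if $\ell(g)=i\in I$, then $p_\pi(g)g$ lies in $S$ and has label $\pi(i)$.

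*Following* the pointer $\pi$ means moving from $g$ to $p_\pi(g)g$. We use two kinds of wiring.

* A **path wiring** has $I=\mathbb N$ and the single map $i\mapsto\max(i-1,0)$.
* A **tree wiring** has the finite binary words as labels, with the maps $u\mapsto u0$ and $u\mapsto u1$. Sites labelled by the empty word are *roots*. Given (W2), condition (W1) holds as soon as the roots are syndetic.

We say that $G$ has **sparse** wirings of a given kind if the following holds for some constant $C$. There are arbitrarily large finite symmetric sets $F\ni e$ for which such a wiring exists with $S$ being $F^4$-spaced and $|D|\le|F|^C$.

Sparseness lets us pass to a binary alphabet.

**Lemma 1.** *Let $F\ni e$ be finite and symmetric, with $N=|F|$ sufficiently large. If $|A_0|\le2^{N/2}$, then the subshift of $(A_0\sqcup\{0\})^G$ consisting of configurations with $F^4$-spaced support embeds equivariantly in $\{0,1\}^G$.*

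*Proof.* Consider the $2^{N-1}$ sets $P$ with $e\in P\subset F$. If $Pg=P$ with $g\ne e$, then $g\in F$ and $P$ is a union of cosets $h\langle g\rangle$ contained in $F$. So at most $N2^{N/2}$ of these sets have nontrivial stabilizer. Each $P$ has at most $N$ right translates containing $e$.

For large $N$ we have $(2^{N-1}-N2^{N/2})/N\ge2^{N/2}$. We can therefore choose sets $P_a$, for $a\in A_0$, such that $P_ag$ determines $(a,g)$.

Send $z$ to the indicator function of $\bigcup_{z(g)\ne0}P_{z(g)}g$. This map is continuous and equivariant. Two points $u,u'$ of the union lie in the same piece exactly when $u'\in F^2u$. So the pieces can be recovered, and the map is injective. ∎

The next lemma adapts the argument of Aubrun, Barbieri and Thomassé [ABT].

**Lemma 2.** *If $S$ is syndetic, some $c:G\to\{0,1,2\}$ with support $S$ has free orbit closure.*

*Proof.* Let $S$ be $V$-syndetic, and enumerate $G\setminus\{e\}$ as $\gamma_1,\gamma_2,\dots$. Choose an integer $C\ge2$ with
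$$16C|V|^2\sum_{m\ge1}m2^{-Cm/2}\le1.$$
For each $n$, choose $t_1,\dots,t_{Cn}$ so that the sets $Vt_j\cup Vt_j\gamma_n$ are pairwise disjoint. Put $T_n=\bigcup_jVt_j$.

Colour the points of $S$ independently and uniformly by $1$ and $2$. Let $\mathcal A_{n,g}$ be the event that $c(tg)=c(t\gamma_ng)$ for all $t\in T_n$. Each $Vt_jg$ meets $S$, so this event has probability at most $2^{-Cn}$. For each $m$, it shares variables with at most $4|T_n||T_m|$ events $\mathcal A_{m,g'}$. With $x_n=2^{-Cn/2}$ we have
$$x_n\prod_m(1-x_m)^{4|T_n||T_m|}\ge x_n2^{-8|T_n|\sum_m|T_m|x_m}\ge2^{-Cn}.$$
This is the hypothesis of the Lovász local lemma. That lemma and compactness give a colouring $c$ avoiding all the events. Every $c'$ in its orbit closure differs from $\gamma_nc'$ on $T_n$. ∎

Suppose we have a wiring, a colouring $c:S\to\{1,2\}$, a finite set $B$, and *data* $x:I\to B$. Put $x(\infty)=*$, a new symbol, and define
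$$z_x(g)=\begin{cases}\big(c(g),\,(p_\pi(g))_{\pi\in\Pi},\,x(\ell(g))\big)&g\in S,\\0&g\notin S.\end{cases}$$
The alphabet is finite, because the label itself is not recorded. Let $X_x$ be the orbit closure of $z_x$.

**Proposition 3.** *Given a wiring with $V$-spaced support, there is a coloured wiring with the same $I,\Pi,D$ and with $V$-spaced support such that every $X_x$ is free and minimal.*

*Proof.* Colour the given wiring using Lemma 2. Regard the result as a point of $\mathfrak A^G$, where
$$\mathfrak A=\{0\}\sqcup\big(\{1,2\}\times D^\Pi\times(I\cup\{\infty\})\big)$$
and $I\cup\{\infty\}$ is the one-point compactification of $I$. Each $i\in I$ is isolated. So the spacing condition, (W2), and (W1) with fixed witnessing sets are all closed and invariant conditions. Every point of the orbit closure is therefore a $V$-spaced wiring whose colouring has free orbit closure.

Let $Y$ be a minimal subset of this orbit closure. Let $O\subset Y$ be the open set of points for which $e$ has a label in $I$. Its boundary in $Y$ is nowhere dense. By Baire's theorem, there is $y\in Y$ with $gy\notin\partial O$ for all $g$.

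For each $g$, every $y'\in Y$ near $y$ satisfies $y'(g)=y(g)$ exactly. This is clear if $y(g)$ is isolated in $\mathfrak A$. Otherwise $g$ has label $\infty$, so $gy\notin\overline O$, and nearby points also give $g$ the label $\infty$.

By minimality, $\{g:(gy)|_T=y|_T\}$ is thus syndetic for every finite $T$. Use the coloured wiring $y$. Each $z_x$ is a sitewise function of $y$, so $X_x$ is minimal. It factors onto the orbit closure of the colouring, so it is free. ∎

## 4. Proof of Theorem B

### 4.1 Constructing tree wirings

**Lemma 4.** *Every non-amenable group has sparse tree wirings.*

*Proof.* By Følner's criterion, after taking a power, there is a finite $U\subset G$ with $|UT|\ge2|T|$ for all finite $T$. Let $F\ni e$ be symmetric of size $N\ge2$, and let $S$ be a maximal $F^4$-spaced set.

Put $R=\lceil\log_2(3N^4)\rceil$ and $D=F^4U^R$. Then $|D|\le N^C$, with $C$ depending only on $U$. Since $S$ is $F^4$-syndetic, every finite $T\subset S$ satisfies
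$$|DT\cap S|\ge|U^RT|/N^4\ge3|T|.$$
Hall's marriage theorem gives an injection $f:S\times\{0,1,2\}\to S$ with $f(g,a)\in Dg$.

Take the syndetic set $f(S\times\{2\})$ as the roots. For $a=0,1$, let pointer $a$ lead from $g$ to $f(g,a)$. Give label $u$ to each site reached from a root along the word $u$, and label $\infty$ to the rest of $S$. Injectivity of $f$ makes this well defined. ∎

**Lemma 5.** *If a finitely generated subgroup of $G$ has a virtually solvable quotient of exponential growth, then $G$ has sparse tree wirings.*

*Proof.* We use the following consequence of results of Groves and Tits, proved in [Br, §§2–5]. A finitely generated solvable group that is not virtually nilpotent has a finite-index subgroup with a homomorphism to the affine group of a local field $\mathbb K$, whose image is non-abelian and contains a map with multiplier $|\lambda|>1$.

Such an image contains a nontrivial translation. After a change of coordinate, some subgroup $H\le G$ therefore has a surjection $\theta$ onto the group generated by $\xi\mapsto\lambda\xi$ and $\xi\mapsto\xi+1$. This group contains the translations by the subring $R\subset\mathbb K$ generated by $\lambda^{\pm1}$.

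Choose representatives $t$ for the cosets $Ht$, and define $\xi:G\to R$ by $\xi(ht)=\theta(h)(0)$. Then $\xi(hg)=\theta(h)(\xi(g))$ for all $h\in H$ and $g\in G$.

Characters separate points, so there is a continuous homomorphism $\chi:\mathbb K\to\mathbb T^3$ taking three distinct values $c_0,c_1,c_\#$ on $R$. Fix the usual invariant metric on $\mathbb T^3$. For some constant $L$ we have $d(\chi(\eta),0)\le L|\eta|$ for all $\eta$. (In the non-archimedean case, $\chi$ vanishes near $0$.) Now choose, in order:

* $\varepsilon>0$ such that $c_0,c_1,c_\#$ are more than $6\varepsilon$ apart;
* a finite $\Delta\subset R$ with $\chi(\Delta)$ being $\varepsilon$-dense in $\chi(R)$, and put $b=1+\max_{\delta\in\Delta}|\delta|$;
* a positive power $\beta$ of $\lambda$ with $Lb\sum_{i\ge1}|\beta|^{-i}<\varepsilon$;
* a finite $D_0\subset H$ containing lifts of $\xi\mapsto\xi+\delta$ and $\xi\mapsto\beta\xi+\delta$ for all $\delta\in\Delta$.

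Since $\lambda^{-j}\to0$, there are arbitrarily large symmetric sets $F\ni e$ in $H$ such that each element of $F^4$ acts as a translation of size at most $\min(1,\varepsilon/L)$. Let $S$ be a maximal $F^4$-spaced subset of $G$. Put $D=F^4D_0$, so that $|D|\le|D_0||F|^4$.

Call $g\in S$ a root if $\chi(\xi(g))$ is within $2\varepsilon$ of $c_\#$. The roots are $D$-syndetic: apply a suitable translation from $D_0$, then move into $S$ using $F^4$. In the same way, for $g\in S$ and $a\in\{0,1\}$ there is $g'\in Dg\cap S$ with
$$|\xi(g')-\beta\xi(g)|\le b,\qquad d(\chi(\xi(g')),c_a)\le2\varepsilon.$$
Let pointer $a$ lead from $g$ to $g'$.

Suppose $g_0,\dots,g_k$ is the path from a root along the word $a_1\cdots a_k$. For $0\le j\le k$,
$$|\beta^{-j}\xi(g_k)-\xi(g_{k-j})|\le b\sum_{i\ge1}|\beta|^{-i}.$$
So $\chi(\beta^{-j}\xi(g_k))$ is within $3\varepsilon$ of $c_{a_{k-j}}$ when $j<k$, and within $3\varepsilon$ of $c_\#$ when $j=k$. Hence $g_k$ determines both $k$ and the word. Label it by this word, and label the unreached sites of $S$ by $\infty$. ∎

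### 4.2 Tree wirings give universality

**Proposition 6.** *If $G$ has sparse tree wirings, then $\cong_G$ is universal.*

Identify $2^{F_2}$ with $2^{\mathbb N}$ by an enumeration of $F_2$. The shift action of $F_2$ on this space has universal orbit relation [DJK]. We will store information about every translate of $r\in2^{\mathbb N}$ in the tree. Sparse coding of all translates is an idea from [MSS, Ma]. Here random passwords will exclude unintended conjugacies.

*Proof.* Take a tree wiring with $F^4$-spaced support and $|D|\le|F|^C$, where $F$ is large, and apply Proposition 3. Let the roots be $V$-syndetic. Let $m$ be the least integer with
$$2^m\ge(2|D|)^8.$$
Identify the set $\Lambda$ of generators of $F_2$ and their inverses with the four binary words of length two.

**Addresses.** Let $W_1\subset W_2\subset\cdots$ be finite sets exhausting $G$. We choose positive multiples $k_n$ of $4$ inductively. Write
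$$M_n=2^{k_n},\qquad E_n=W_nD^{\,n+1+k_n}V.$$
Take $k_n$ larger than the length of every word labelling a site of $E_1\cup\dots\cup E_{n-1}$, and so large that
$$|E_n|\,2^{-mk_n/4}\le2^{-n},\tag{2}$$
$$|V|\,|D|^{n+2M_n}\,2^{n(1+2\sqrt{M_n})}\cdot2^{1-mM_n/2}\le2^{-n}.\tag{3}$$
By the choice of $m$, both left sides tend to $0$ as $k_n\to\infty$.

The *addresses of stage $n$* are the $M_n$ words $1^n0u$ with $|u|=k_n$. No address is a prefix of another address, of any stage.

**The coding.** For each address $v$ of stage $n$, choose *passwords* $q_{v,1},q_{v,2},\dots$ and *values* $h_v(\sigma)$ for $\sigma\in\{0,1\}^n$. All of these are independent and uniform in $\{0,1\}^m$.

A label is *live* if it has the form
$$u=v\,q_{v,1}s_1\cdots q_{v,j}s_j\qquad(j\ge0,\ s_i\in\Lambda).$$
It then has address $v$, depth $j$, and word $w(u)=s_1\cdots s_j$. A fixed label has at most one possible address and depth. If that depth is $j$, the label is live with probability $2^{-mj}$.

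For $r\in2^{\mathbb N}$ and such a live $u$, with $v$ of stage $n$, put
$$x_r(u)=\Big(q_{v,j+1},\ h_v\big((w(u)\cdot r)|_n\big)\Big).$$
We call the second entry the value at $u$. Give the empty word the datum "root", and every other label the datum "blank". Write $z_r$ and $X_r$ for $z_{x_r}$ and $X_{x_r}$.

The map $r\mapsto X_r$ is Borel, and each $X_r$ is free and minimal. The number of nonzero symbols is $2|D|^2(2^{2m}+3)$, which is bounded by a fixed polynomial in $|F|$. For large $F$, Lemma 1 embeds all the $X_r$ in $\{0,1\}^G$ by a single map. It remains to show that, almost surely, $r\mapsto X_r$ is a reduction.

**Equivalent points give conjugate subshifts.** For $s\in\Lambda$, define a block map $\psi_s$ as follows. At a site with datum $(q,h)$, follow the pointers along the binary word $qs$, and replace $h$ by the value found there. Change nothing else, and do nothing where this procedure is undefined.

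If $u$ is live with datum $(q,h)$, then $uqs$ is live with word $w(u)s$. Thus $\psi_s(z_r)=z_{s\cdot r}$. The map $\psi_{s^{-1}}\psi_s$ fixes $z_r$, and hence fixes $X_r$ pointwise. So $\psi_s:X_r\to X_{s\cdot r}$ is a conjugacy.

**Excluding other conjugacies.** By (2) and the Borel–Cantelli lemma, almost surely the following holds for all large $n$:

**(a)** No site of $E_n$ has a live label of depth greater than $k_n/4$.

Fix a block map $\varphi$ with window $W$, and choose $j$ with $2^{mj}\ge6|W|$. Consider $n$ so large that $W\subset W_n$ and $k_n/4\ge j$. Write $M=M_n$. A *scenario* at stage $n$ consists of:

* a site $g(u)$ for each prefix $u$ of a stage-$n$ address, with $g(\emptyset)\in V$ and $g(ua)\in Dg(u)$;
* strings $\sigma$ and $\tau_w$ in $\{0,1\}^n$, where $w$ ranges over words in $\Lambda$ of length at most $k_n/4$, such that $\tau_w\ne\sigma$ whenever $|w|\le j$.

There are at most $n+2M$ nonempty prefixes and at most $2\sqrt M$ words $w$. So the number of scenarios is at most
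$$|V|\,|D|^{n+2M}\,2^{n(1+2\sqrt M)}.\tag{4}$$

A scenario and the random choices determine a pattern $\tilde z$ on $E_n$. It is defined like $z_r$, except for the values at live labels. Suppose a live label $u$ on $E_n$ has address $v$ of stage $n'$. The choice of the $k_i$ forces $n'\le n$. Give $u$ the value $h_v(\tau_{w(u)}|_{n'})$ if its depth is at most $k_n/4$, and the value $0^m$ otherwise. This definition does not involve $r$.

For each stage-$n$ address $v$ we have $Wg(v)\subset E_n$, so $\varphi(\tilde z)(g(v))$ is defined. The scenario *succeeds* if this symbol carries the value $h_v(\sigma)$ for every such $v$.

**Claim.** *Each scenario succeeds with probability at most $2^{1-mM/2}$.*

Let $Q$ be the set of labels on $\bigcup_vWg(v)$. This set is not random, and $|Q|\le|W|M$. Call a stage-$n$ address $v$ *exposed* if $Q$ contains a live label with address $v$ and depth greater than $j$.

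These events depend on disjoint sets of passwords, so they are independent. Their probabilities sum to at most
$$|W|M2^{-m(j+1)}\le M2^{-m}/6.$$
Put $t=M/2$. Since $t!\ge(t/3)^t$, the probability that at least $t$ addresses are exposed is at most
$$\frac{(M2^{-m}/6)^t}{t!}\le2^{-mt}.$$

Now condition on passwords for which fewer than $t$ addresses are exposed. If $v$ is not exposed, the live labels in $Q$ with address $v$ use only values $h_v(\tau_w)$ with $\tau_w\ne\sigma$. So the whole family of outputs $\varphi(\tilde z)(g(v'))$ is independent of the family of variables $h_v(\sigma)$ with $v$ unexposed. The conditional probability of success is at most $2^{-mt}$. This proves the claim.

By the claim, (3), (4) and Borel–Cantelli, almost surely:

**(b)** For each of the countably many block maps $\varphi$, no scenario succeeds at any sufficiently large stage.

Fix random choices satisfying (a) and (b). Suppose $\varphi(X_r)=X_{r'}$ but $r'\notin F_2\cdot r$.

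Every translate of $z_{r'}$ has a site in $V$ marked "root". From any site so marked, following the pointers along $u$ leads to the datum $x_{r'}(u)$. These conditions are closed, so they also hold in $\varphi(z_r)\in X_{r'}$. Choose such a site $g(\emptyset)\in V$ for $\varphi(z_r)$, and define $g(u)$ by following its pointers.

Put $\sigma=r'|_n$ and $\tau_w=(w\cdot r)|_n$. For large $n$ this is a scenario, because $r'$ differs from each of the finitely many points $w\cdot r$ with $|w|\le j$. By (a), $\tilde z=z_r|_{E_n}$. So the scenario succeeds for every large $n$, contradicting (b). ∎

Lemmas 4 and 5 and Proposition 6 prove Theorem B.

## 5. Proof of Theorem C

**Lemma 7.** *If $G$ has a finitely generated subgroup $H$ that is not virtually cyclic, then $G$ has sparse path wirings.*

*Proof.* Let $B_R$ be the word ball of radius $R$ in $H$. Put $d(g,g')=|g'g^{-1}|_H$, with distance $\infty$ between different cosets. Groups of linear growth are virtually cyclic [WD], so $|B_R|/R$ is unbounded.

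Fix $\rho\ge1$, and put $F=B_\rho$ and $D=F^5$. A *track of level $n$* is a sequence $g_0,\dots,g_n$ with $d(g_i,g_j)=5\rho|i-j|$. Since $H$ is infinite, tracks of every level start at every point.

Starting with $a_0=4\rho$, put $c_n=a_n+5\rho n$. Choose $R_n$ with
$$|B_{R_n}|>\big(2(R_n+c_n)+1\big)|B_{c_n}|,$$
and put $a_{n+1}=2(R_n+c_n)$.

Fix a top level $K$. For $n=K,K-1,\dots,0$ in turn, choose a maximal family of level-$n$ tracks that are at distance greater than $a_n$ from each other and from all tracks already chosen. Their union is $F^4$-spaced. On each track, give $g_i$ the label $i$ and point it to $g_{\max(i-1,0)}$.

We claim that label $n\le K$ occurs within distance $R_n+2c_n$ of every $g$. The ball of radius $R_n+c_n$ about $g$ has diameter at most $a_{n+1}$. So it meets at most one chosen track of level greater than $n$, in at most $a_{n+1}+1$ points.

By the choice of $R_n$, some $h$ within $R_n$ of $g$ is more than $c_n$ from all those higher tracks. A level-$n$ track starting at $h$ is then more than $a_n$ from them. By maximality, it is within $a_n$ of a chosen level-$n$ track. This proves the claim.

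The bound does not depend on $K$. A limit point as $K\to\infty$, with labels in the compact space $\mathbb N\cup\{\infty\}$, is the required wiring. ∎

Apply Proposition 3 to this wiring, with $\rho$ large. Let $\mathbb F$ be the field with two elements. The group $\Gamma=\mathrm{SL}_3(\mathbb F[t])$ acts on the compact group $\mathbb F[[t]]^3$ and preserves Haar measure. The action is essentially free, because the fixed set of a nonidentity matrix is a closed subgroup of infinite index.

The group $\Gamma$ is infinite and has property (T) [BHV]. By Adams and Spatzier [AS], an essentially free probability-preserving action of such a group has a non-treeable orbit relation.

For $\xi=\sum_i\xi_it^i\in\mathbb F[[t]]^3$, let $x_\xi(i)$ consist of $\xi_i$ together with a flag recording whether $i=0$. Write $z_\xi$ and $X_\xi$ for the resulting point and free minimal subshift. By Lemma 1, we may regard all the $X_\xi$ as binary subshifts.

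For $\gamma=\sum_{j\le k}\gamma_jt^j\in\Gamma$, we have
$$(\gamma\xi)_i=\sum_{j\le\min(i,k)}\gamma_j\xi_{i-j}.$$
A block map computes this by following at most $k$ pointers and stopping at a flag. It sends $z_\xi$ to $z_{\gamma\xi}$, and the block map for $\gamma^{-1}$ inverts it. So $X_\xi$ and $X_{\gamma\xi}$ are conjugate.

The Borel map $\xi\mapsto X_\xi$ is injective. Indeed, consider a site of $z_\xi$ with datum other than $*$, whose pointer path first meets a flag after exactly $i$ steps. Such a site exists, has label $i$, and displays $\xi_i$. So the finite patterns of $X_\xi$ determine $\xi$.

Thus the orbit relation of $\Gamma$ is isomorphic to a Borel subrelation of a restriction of $\cong_G$. Treeability passes to Borel restrictions and subrelations [JKL, Proposition 3.3]. Hence $\cong_G$ is not treeable.

**The Toeplitz case.** A configuration is *Toeplitz* if each site lies in a coset of a finite-index subgroup on which the configuration is constant. Its orbit closure is a Toeplitz subshift, and is minimal.

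For $G=\mathbb Z\times\mathbb Z^{d-1}$, we replace Proposition 3 by an explicit wiring. Take $S=5\rho\mathbb Z^d$ and a constant colouring. Choose nested cosets $C_n$ of $2^n\mathbb Z^{d-1}$, for $n\ge0$, with empty intersection. For $j\in C_n\setminus C_{n+1}$, label $5\rho(i,j)$ by the residue of $i$ in $\{0,\dots,2^n-1\}$. If this label is positive, point to $5\rho(i-1,j)$; otherwise point to the site itself.

Each $z_\xi$ is Toeplitz, and so is its image under the block map of Lemma 1. A period of $z_\xi$ preserves $S$ and the flagged sites. It therefore has the form $5\rho(p,q)$, where $2^n\mid p$ and $C_n+q=C_n$ for every $n$. So the period is zero.

All points of a minimal flow of an abelian group have the same stabilizer, so $X_\xi$ is free. The rest of the argument is unchanged. ∎

## 6. Proof of Theorem E

The flows without characteristic measures in [FSZ] are built over a Cantor alphabet. Theorem E shows that for $\mathbb Z$ no subshift can replace them. As in Section 2, applying a block map enlarges a window by only a bounded amount, and a window holds limited information.

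Let $X$ be a $\mathbb Z$-subshift with topological entropy $h$ and with $p(n)$ words of length $n$. Let $\mathcal M$ be its set of measures of maximal entropy. This set is nonempty, compact, convex and invariant under $\mathrm{Aut}(X)$. Below, $H$ denotes Shannon entropy and $I$ denotes mutual information.

Call a pair of random variables $(\theta,x)$ *admissible* if $\theta$ takes finitely many values and the law of $x\in X$, conditioned on each value of $\theta$, lies in $\mathcal M$. Define
$$C_n=\sup\{I(\theta;x_{[0,n)}):(\theta,x)\text{ admissible}\}.$$
By subadditivity, every measure in $\mathcal M$ gives words of length $n$ entropy at least $nh$. So $H(x_{[0,n)}\mid\theta)\ge nh$, and
$$0\le C_n\le\log p(n)-nh=o(n).\tag{5}$$

Fix automorphisms $g_1=\mathrm{id},g_2,\dots,g_k$ and a length $L$. Let $[-r,r]$ be a window for all the $g_j^{-1}$. For $\nu\in\mathcal M$, put
$$d(\nu)=I\big(J;(g_Jx)_{[0,L)}\big),$$
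where $x$ has law $\nu$ and $J$ is independent and uniform on $\{1,\dots,k\}$. The function $d$ is continuous. It vanishes exactly when all the measures $g_j\nu$ agree on words of length $L$. Let $\varepsilon=\min_{\mathcal M}d$.

Let $(\theta,x)$ be admissible. Take $J$ independent of this pair, and put $y=g_Jx$. Then $((J,\theta),y)$ is admissible. For $n\ge L$, stationarity and the chain rule give
$$C_{n+2r}\ge I(J;y_{[-r,n+r)})+I(\theta;y_{[-r,n+r)}\mid J)\ge\varepsilon+I(\theta;x_{[0,n)}).$$
The bound on the first term holds because the law of $x$ lies in $\mathcal M$. The bound on the second holds because $J$ and $y_{[-r,n+r)}$ determine $x_{[0,n)}$.

Hence $C_{n+2r}\ge C_n+\varepsilon$ for all $n\ge L$, and (5) forces $\varepsilon=0$.

So the closed sets
$$\{\nu\in\mathcal M:\ g\nu\text{ and }\nu\text{ agree on words of length }L\},\qquad g\in\mathrm{Aut}(X),\ L\ge1,$$
have the finite intersection property. Any measure in their intersection is characteristic. ∎
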